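\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\pcr}{pcr}
\DeclareMathOperator{\ocr}{ocr}
\DeclareMathOperator{\iocr}{iocr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A quantitative strong Hanani--Tutte theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the strong Hanani--Tutte theorem, a graph is planar as soon as it has a drawing in which no two independent edges cross an odd number of times. We show that this criterion is stable. If only $k$ pairs of independent edges cross oddly, then the graph can be redrawn with at most $k\cdot e^{O(\sqrt{\log k\log\log k})}=k^{1+o(1)}$ crossings, so that all edges outside these $k$ pairs are free of crossings. Nothing is assumed about the degrees or about the crossings of adjacent edges. Hence the crossing number is almost linear in the \emph{independent} odd crossing number. The best previous bound was quadratic.

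Clustered graphs behave differently. Already with three clusters, each inducing a connected subgraph, $k$ odd pairs can force $\Omega(k^2)$ crossings.
\end{abstract}

\section{Introduction}

The parity approach to planarity was started by Hanani~\cite{Ha34} in 1934 and turned into an algebraic theory by Tutte~\cite{Tu70}. Its central result, the strong Hanani--Tutte theorem, recognizes a planar graph from very little information: it is enough to draw the graph so that every two independent edges cross an even number of times. Tutte's aim, however, was a theory of crossing numbers. For that one has to know what a drawing with \emph{few} odd pairs says about the graph, and this is the subject of the present paper.

More precisely, two edges are \emph{independent} if they have no common vertex, and they form an \emph{odd pair} in a drawing if they cross an odd number of times. An edge that belongs to no independent odd pair is \emph{independently even}. Minimizing over all drawings of $G$ in the plane the number of crossings, of crossing pairs of edges, of odd pairs, and of independent odd pairs, we obtain four parameters
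\[
\crn(G)\ \ge\ \pcr(G)\ \ge\ \ocr(G)\ \ge\ \iocr(G).
\]
The last one is the \emph{independent odd crossing number}. The strong Hanani--Tutte theorem says that $\iocr(G)=0$ implies $\crn(G)=0$.

\paragraph{A brief history of odd crossing numbers.}
Pach and T\'oth~\cite{PT00} began the systematic comparison of these parameters and proved $\crn(G)\le 2\ocr(G)^2$. Pelsmajer, Schaefer and \v{S}tefankovi\v{c}~\cite{PSS10} extended the quadratic bound to independent pairs. They showed that the independently even edges of a drawing can be freed from crossings, and deduced $\crn(G)\le\binom{2\iocr(G)}{2}$. Equality of the parameters fails: there are graphs with $\ocr<\crn$~\cite{PSS08} and graphs with $\iocr<\ocr$~\cite{FPSS12}. On the other hand, $\iocr$ has recently been shown to equal $\crn$ for complete and complete bipartite graphs~\cite{SS26}.

For the pair crossing number, separator theorems for string graphs have led to $\crn(G)=O(\pcr(G)^{3/2})$~\cite{So22}. There are also near-linear bounds with the sum of the squared degrees as an additive term~\cite{KM04,So22}. Such a term pays for all adjacent pairs in advance, and it can be arbitrarily larger than the crossing number. To our knowledge, no subquadratic bound in terms of $\iocr(G)$ was known for $\crn(G)$, or even for $\ocr(G)$.

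\paragraph{Crossings of adjacent edges.}
A drawing without any odd pair already contains the rotation system of an embedding. Once adjacent edges may cross oddly, the parities at a vertex describe only a tournament, which need not be transitive, and the rotations have to be found anew.

This is where variants of the strong theorem tend to break down. Fulek, Kyn\v{c}l, Malinovi\'c and P\'alv\"olgyi~\cite{FKMP15} proved such variants for clustered graphs with two clusters and for clustered graphs with connected clusters. They also gave a counterexample with three clusters, which rests on a non-transitive order. (Clustered planarity was later shown to be polynomial by other means~\cite{FT22}.) Gutwenger, Mutzel and Schaefer~\cite{GMS14} used this counterexample to refute a conjecture of Schaefer~\cite[Conjecture~1.2]{Sch13}. The conjecture stated that independently even edges can be freed from crossings without creating new independent odd pairs. The strong theorem also fails on the orientable surface of genus~$4$~\cite{FK19}.

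\paragraph{Notation.}
The theorems of this section concern simple graphs. The proofs also use multigraphs, which may have loops and parallel edges. Every edge has two \emph{ends} (half-edges). A path may consist of a single vertex. Sets of edges are identified with vectors over $\Z_2$, and $Z(G)$ is the cycle space of $G$.

A \emph{form} is an alternating bilinear form $A$ on $\Z_2^{E(G)}$. It is determined by its \emph{support} $\supp A$, the set of pairs $\{e,f\}$ with $A(e,f)=1$, and we write $|A|=|\supp A|$. The form supported on the single pair $\{g,h\}$ is denoted by $g\wedge h$. A set $S$ of pairs of edges \emph{joins} two edge sets if some pair of $S$ has one edge in the first set and the other edge in the second. An edge is \emph{$S$-free} if it lies in no pair of $S$. Finally, we put
\[
L(x)=\exp\sqrt{\ln(x+16)\,\ln\ln(x+16)}.
\]
Note that $L(x)\ge\max\{5,\ln(x+16)\}$, that $L(x)=x^{o(1)}$, and that $L(x^2)\le L(x)^{O(1)}$.

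\paragraph{Hanani--Tutte theorem with few odd pairs.}
Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If a drawing $\mathcal D$ of a graph $G$ has $k$ independent odd pairs, then $G$ has a drawing with at most $k\,L(k)^C$ crossings in which all independently even edges of $\mathcal D$ are free of crossings.
\end{theorem}

The case $k=0$ is the strong Hanani--Tutte theorem, which the proof does not use. The theorem lowers the exponent in the result of~\cite{PSS10} from $2$ to $1+o(1)$. It also shows that Schaefer's conjecture is nearly true when the odd pairs are only counted.

\begin{corollary}
Every graph $G$ satisfies $\iocr(G)\le\crn(G)\le\iocr(G)\,L(\iocr(G))^C$.
\end{corollary}

So all parameters between $\iocr$ and $\crn$ agree up to a subpolynomial factor. These include the odd, pair and algebraic crossing numbers, whether or not adjacent edges are counted.

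\paragraph{Clustered graphs.}
In a \emph{flat clustered graph} the vertices are partitioned into clusters. In a \emph{clustered drawing} the clusters are enclosed by disjoint discs, and no edge meets the boundary of a disc more than once. A clustered graph is \emph{c-planar} if it has a clustered drawing without crossings, and \emph{c-connected} if each cluster induces a connected subgraph. The strong Hanani--Tutte theorem holds for c-connected clustered graphs~\cite[Theorem~3]{FKMP15}, but it has no subquadratic quantitative version.

\begin{theorem}\label{thm:clustered}
For every $W\ge1$ there is a c-connected flat clustered graph with three clusters that has a clustered drawing with $O(W)$ odd pairs, while each of its clustered drawings has at least $W^2$ crossings.
\end{theorem}

\paragraph{Organization.}
Section~\ref{sec:layouts} translates drawings into tournaments. In Section~\ref{sec:trees} we find a spanning tree whose fundamental cycles form few odd pairs. Section~\ref{sec:sort} contains two stability properties of Quicksort on tournaments. In Section~\ref{sec:strong} we use them to choose the rotations and prove Theorem~\ref{thm:main}. Theorem~\ref{thm:clustered} is proved in Section~\ref{sec:clusters}, and Section~\ref{sec:remarks} lists open problems.

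\section{Layouts}\label{sec:layouts}

A \emph{tournament} on a finite set $X$ is a map $\theta\colon X\times X\to\Z_2$ with $\theta(x,x)=0$ and $\theta(x,y)+\theta(y,x)=1$ for $x\ne y$. We say that $x$ \emph{precedes} $y$ if $\theta(x,y)=1$. We regard linear orders as tournaments, and we extend $\theta$ bilinearly to subsets of $X$. A set $M\subseteq X$ is a \emph{module} if every element outside $M$ precedes all of $M$ or follows all of $M$.

A \emph{layout} $\theta$ of a multigraph consists of a tournament on the vertices, also denoted by $\theta$, and a \emph{local tournament} $\theta_v$ on the ends at each vertex $v$. In the absence of loops we view $\theta_v$ as a tournament on the edges at $v$. A layout defines a tournament on all ends: two ends at the same vertex $v$ are compared by $\theta_v$, and ends at different vertices are compared like their vertices. The layout is \emph{linear} if all its tournaments are linear orders.

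For an edge set $z$, let $\hat z$ be the set of its ends and $\hat z_v$ the set of its ends at $v$. The formula
\[
I_\theta(z,z')=\theta(\hat z,\hat z')+|z\cap z'|
\]
defines a form. In a linear layout, $I_\theta(e,f)=1$ exactly when the ends of $e$ and $f$ alternate. If $z,z'\in Z(G)$, then the sets $\hat z_v$ and $\hat z'_v$ have even size, so
\begin{equation}\label{eq:cycles}
I_\theta(z,z')=|z\cap z'|+\sum_v\theta_v(\hat z_v,\hat z'_v).
\end{equation}
Similarly, if a $u$--$u'$ path $P$ and a $w$--$w'$ path $P'$ have no common vertex, then
\begin{equation}\label{eq:paths}
I_\theta(P,P')=\theta(u+u',\,w+w').
\end{equation}

\begin{lemma}\label{lem:drawing}
Let $A$ be the form whose support is the set of independent odd pairs of a drawing of a graph $G$. Then $G$ has a layout $\theta$ such that $A$ and $I_\theta$ agree on $Z(G)\times Z(G)$.
\end{lemma}

\begin{proof}
Let $A_0$ be the form supported on all odd pairs. Let $\theta_v$ list the ends at $v$ in clockwise order, and choose the tournament on the vertices arbitrarily. Orient the edges, and consider two cycles $z,z'$. Replace every vertex by a small disc. Draw $z$ along its edges and $z'$ along copies of its edges shifted slightly to the left, using straight segments inside the discs.

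The two closed curves cross an even number of times. The number of crossings outside the discs has the parity of $A_0(z,z')$. In the disc of $v$ the parity is $\theta_v(\hat z_v,\hat z'_v)$ plus the number of common ends at which the original precedes the copy. The original precedes the copy at exactly one end of each common edge. By~\eqref{eq:cycles}, $A_0(z,z')=I_\theta(z,z')$.

Reversing two edges $e,f$ in the local tournament of their common vertex adds $e\wedge f$ to $I_\theta$. We do this for all adjacent odd pairs.
\end{proof}

A set $S$ of pairs of edges is \emph{blocking} if the following holds for all vertices $a_1,a_2,a_3,b_1,b_2,b_3$, not necessarily distinct, and all $a_i$--$b_j$ paths $P_{ij}$: there are $i\ne k$ and $j\ne l$ such that $P_{ij}$ and $P_{kl}$ have a common vertex or are joined by $S$. The next lemma is the classical parity obstruction for $K_{3,3}$, together with its outerplanar analogue.

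\begin{lemma}\label{lem:obstruction}
Let $\theta$ be a layout of a multigraph $G$.
\begin{enumerate}
\item[(a)] If a form $A$ agrees with $I_\theta$ on $Z(G)\times Z(G)$, then $\supp A$ is blocking.
\item[(b)] Among any three internally disjoint $u$--$v$ paths, each having an inner vertex, some two are joined by $\supp I_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $P_{ij}$ and $P_{kl}$ are vertex-disjoint whenever $i\ne k$ and $j\neq l$. Then the six vertices are distinct. Put $c_{ij}=P_{ij}+P_{i3}+P_{3j}+P_{33}\in Z(G)$. Expanding the right-hand side shows that every form $F$ satisfies
\[
\sum_{i<k,\ j\ne l}F(P_{ij},P_{kl})=F(c_{11},c_{22})+F(c_{12},c_{21}).
\]
So this sum is the same for $A$ and for $I_\theta$. By~\eqref{eq:paths} it equals $\sum\theta(a_i+b_j,a_k+b_l)$. The terms $\theta(a_i,a_k)$, $\theta(a_i,b_l)$ and $\theta(b_j,a_k)$ occur an even number of times, and the remaining terms add up to $3\sum_{j\ne l}\theta(b_j,b_l)=1$. Hence $A(P_{ij},P_{kl})=1$ for one of the pairs.

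(b) Split the $i$th path at an inner vertex $x_i$ into a $u$--$x_i$ path $U_i$ and an $x_i$--$v$ path $V_i$. By~\eqref{eq:paths},
\[
\sum_{i\ne j}I_\theta(U_i,V_j)=\sum_{i\ne j}\theta(u+x_i,\,x_j+v)=\sum_{i\neq j}\theta(x_i,x_j)=1.\qedhere
\]
\end{proof}

\section{Spanning trees}\label{sec:trees}

Let $T$ be a spanning tree of a multigraph. The edges outside $T$ are its \emph{chords}, and $z_e$ is the unique cycle in $T+e$. Given a set $S$ of pairs of edges, a pair of chords $\{e,f\}$ is \emph{spoiled} if $(g\wedge h)(z_e,z_f)=1$ for some $\{g,h\}\in S$. In other words, $S$ joins $z_e$ and $z_f$ by a pair that is not contained in $z_e\cap z_f$. Every form supported in $S$ vanishes on $(z_e,z_f)$ unless $\{e,f\}$ is spoiled.

\begin{theorem}\label{thm:tree}
Let $S$ be a blocking set in a connected multigraph $G$. Then $G$ has a spanning tree with at most $|S|\,L(|S|)^{O(1)}$ spoiled pairs, such that for every $S$-free chord $e$ all edges of $z_e$ are $S$-free.
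\end{theorem}

We build the tree by repeated contraction, as Alon, Karp, Peleg and West~\cite{AKPW95} did for trees of low stretch. Lemma~\ref{lem:partition} is a standard decomposition, close to the boundary-linked decomposition of~\cite{GRST21}. The dichotomy in Lemma~\ref{lem:root} is modelled on the light and bad clusters of Chuzhoy and Tan~\cite{CT22}, and its proof uses Leighton's method of routing a nonplanar graph along random paths~\cite{Le83}.

We need one external result. It was obtained by Andersen and Feige~\cite{AF09} from the work of R\"acke~\cite{Ra08} and of Abraham, Bartal and Neiman~\cite{ABN08}.

\begin{theorem}[\cite{AF09}]\label{thm:congestion}
Every connected loopless multigraph with at most $m$ edges has a random spanning tree $U$ such that the expected load of each edge is at most $\kappa=O(\log^2(m+2))$. Here the load of $g\in U$ is the number of edges between the two components of $U-g$, and the load of $g\notin U$ is zero.
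\end{theorem}

The result is stated in~\cite{AF09} for graphs with capacities. For multigraphs, merge each class of parallel edges into one edge with the corresponding capacity, and represent it in $U$ by a uniformly random member of the class.

In the next three lemmas, $G$ is a connected multigraph with at least two vertices and at most $m$ non-loop edges, and $S$ is blocking. Loops are ignored in these lemmas. We fix $0<\varepsilon<1$, assume $\kappa\ge1$, and put
\[
\alpha=\frac1{4\log_2(m+1)},\qquad K=\frac{19\kappa^2}{\alpha}.
\]
Given a partition of $V(G)$ into \emph{parts}, an edge between two parts has weight $1$ and an edge inside a part has weight $\varepsilon$. Let $\mu(v)>0$ be the total weight of the edges at $v$. For a subset $X$ of a part $C$, let $\delta(X)$ be the number of edges between $X$ and $C\setminus X$.

\begin{lemma}\label{lem:partition}
There is a partition with at most $\varepsilon|E(G)|$ edges between different parts such that
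\[
\delta(X)\ge\alpha\min\{\mu(X),\mu(C\setminus X)\}
\]
for every part $C$ and every $X\subseteq C$. In particular, every part induces a connected subgraph.
\end{lemma}

\begin{proof}
Start with a single part, and split a part whenever the inequality fails. This never decreases $\mu$. Let $X$ be the side of a split with fewer vertices. Fewer than $\alpha\mu(X)$ edges are cut, and we charge $\alpha\mu(v)$ to each $v\in X$. A vertex is charged at most $\log_2(m+1)$ times. So the final number $t$ of edges between parts satisfies $t\le\mu(V(G))/4\le(2\varepsilon|E(G)|+2t)/4$.
\end{proof}

Fix such a partition. For a part $C$, let $S_C$ be the set of pairs of $S$ with both edges in $G[C]$. A \emph{flow to} $c\in C$ is a flow in $G[C]$ without directed cycles that carries $\mu(v)$ units from each $v\in C$ to $c$. We write $\varphi(g)\ge0$ for the amount that a flow $\varphi$ sends through an edge $g$.

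\begin{lemma}\label{lem:root}
Every part $C$ has a random \emph{root} $c$ and a flow $\varphi_c$ to $c$ such that $\E\,\varphi_c(g)\le K$ for every edge $g$, and one of the following holds:
\begin{enumerate}
\item[(i)] $\E\,\varphi_c(g)^2\le K^2$ for every edge $g$, or
\item[(ii)] $\mu(C)^2\le K^2|S_C|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $w=\mu(C)$, and let $U$ be the random tree of Theorem~\ref{thm:congestion} for $G[C]$. For $g\in U$, let $X_g$ be a component of $U-g$ with $\mu(X_g)\le w/2$. Then $\mu(X_g)\le\delta(X_g)/\alpha$, and $\delta(X_g)$ is the load of $g$.

To define $\varphi_c$, route everything to $c$ along $U$, average over $U$, and cancel directed cycles. Thus
\begin{equation}\label{eq:flow}
\varphi_c(g)\le\E_U\Bigl[\mathbf 1_{g\in U}\bigl(\mu(X_g)+w\,\mathbf 1_{c\in X_g}\bigr)\Bigr].
\end{equation}

It remains to choose $c$. Let $\gamma$ be the path in $U$ between two independent vertices with distribution $\mu/w$. Then
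\[
\Pr[g\in\gamma]\le\E_U\bigl[\mathbf 1_{g\in U}\,2\mu(X_g)/w\bigr]\le \frac{2\kappa}{\alpha w}.
\]
Let $\gamma'$ be an independent copy of $\gamma$, and let $q$ be the probability that $\gamma$ and $\gamma'$ have a common vertex.

Suppose first that $q\ge1/36$. Condition on the event that the two paths meet, and let $c$ be the first vertex of $\gamma$ that lies on $\gamma'$. If $\mu(X)\le w/2$, then the unconditioned path $\gamma$ meets $X$ with probability at most
\[
\frac{\mu(X)}w+\frac{2\kappa\,\delta(X)}{\alpha w}\le\frac{3\kappa\,\delta(X)}{\alpha w}.
\]
The root can lie in $X$ only if both paths meet $X$. Hence $w\Pr[c\in X]^{1/2}\le18\kappa\,\delta(X)/\alpha$. By~\eqref{eq:flow} and Minkowski's inequality,
\[
\bigl(\E\,\varphi_c(g)^2\bigr)^{1/2}\le\E_U\bigl[\mathbf 1_{g\in U}\,19\kappa\,\delta(X_g)/\alpha\bigr]\le K.
\]
This gives (i), and with it the bound on the first moment.

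Now suppose that $q<1/36$. Let $c$ have distribution $\mu/w$. Then~\eqref{eq:flow} gives $\E\,\varphi_c(g)\le2\kappa/\alpha\le K$. Choose six independent vertices $a_i,b_j$ with distribution $\mu/w$, and connect each $a_i$ to each $b_j$ in a separate independent copy of $U$. Each of the $18$ pairs $(P_{ij},P_{kl})$ with $i<k$ and $j\ne l$ is distributed like $(\gamma,\gamma')$. Since $S$ is blocking,
\[
1\le18\Bigl(q+2|S_C|\Bigl(\frac{2\kappa}{\alpha w}\Bigr)^2\Bigr).
\]
Therefore $w^2\le288\kappa^2|S_C|/\alpha^2$, which implies (ii).
\end{proof}

We now turn a flow $\varphi$ to $c$ into a tree. Every vertex $v\ne c$ of $C$ independently chooses one outgoing edge, with probability proportional to the flow through it. The chosen edges form a spanning tree of $G[C]$. Let $P_v$ be the path from $v$ to $c$ in this tree, and put $p_v(g)=\Pr[g\in P_v]$. Induction along a topological order of the flow gives $\sum_v\mu(v)p_v(g)=\varphi(g)$. The paths $P_v$ are strongly correlated, but an alternating form hardly notices this.

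\begin{lemma}\label{lem:coalesce}
For all vertices $u,v\in C$ and all distinct edges $g,h$,
\[
\Pr\bigl[(g\wedge h)(P_u,P_v)=1\bigr]\le2\bigl(p_u(g)p_v(h)+p_u(h)p_v(g)\bigr).
\]
\end{lemma}

\begin{proof}
Let $W$ and $W'$ be independent random walks from $u$ and $v$ to $c$ with the above transition probabilities. Generate them by always advancing the walk whose current vertex is earlier in the topological order, until they meet. Cutting them at the meeting vertex, write $W=a+b$ and $W'=a'+b'$. Given the heads $a$ and $a'$, the tails $b$ and $b'$ are independent and identically distributed. No vertex is left twice before the meeting, so $(P_u,P_v)$ is distributed like $(a+b,\,a'+b)$.

Since $(g\wedge h)(b,b)=0$, the event in question requires that the pair $\{g,h\}$ joins $a+b$ and $a'$, or that it joins $a$ and $b$. The second event is as likely as the event that the pair joins $a$ and $b'$. So each of the two events is at most as likely as the event that the pair joins $W$ and $W'$.
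\end{proof}

\subsection{Proof of Theorem~\ref{thm:tree}}

We may assume that $S\ne\emptyset$. First we put a maximal forest of $S$-free edges into the tree and contract it. This secures the last claim of the theorem. The set $S$ remains blocking, since vertex-disjoint paths lift to vertex-disjoint paths by adding only $S$-free edges. The fundamental cycles of the final tree lose only $S$-free edges, so the spoiled pairs are the same. We may therefore assume that $G$ has at most $m=2|S|$ non-loop edges.

Put $\varepsilon=1/L(m)$. In any multigraph, let $\omega(e)=\varepsilon$ for loops and $\omega(e)=1$ for all other edges, and write $\|S\|=\sum_{\{g,h\}\in S}\omega(g)\omega(h)$.

\paragraph{1) One round of contraction.}
Take the partition from Lemma~\ref{lem:partition}. Independently in each part, choose a root as in Lemma~\ref{lem:root} and then a tree as above. Let $F$ be the union of these trees, and let $G'=G/F$. The weights $\omega'$ in $G'$ satisfy $\omega'\le\omega$. On the non-loop edges of $G$ outside $F$ they are the weights used in the definition of $\mu$.

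The \emph{lift} of an edge $e=uv$ of $G$ outside $F$ is $\tilde e=e+P_u+P_v$. Let $S'$ consist of the pairs $\{e,f\}$ of edges of $G'$ such that $(g\wedge h)(\tilde e,\tilde f)=1$ for some $\{g,h\}\in S$.

We check that $S'$ is blocking. The lift of a path in $G'$ contains a path between the roots of its first and last part, and it stays within the parts visited by the path. So vertex-disjoint paths have vertex-disjoint lifts. If $\{g,h\}\in S$ joins two such lifts, then $g\in\tilde e$ and $h\in\tilde f$ for an edge $e$ of one path and an edge $f$ of the other. As $\tilde e$ and $\tilde f$ are disjoint, $\{e,f\}\in S'$.

\paragraph{2) The cost of one round.}
We claim that $\E\|S'\|\le5K^2\|S\|$. The lift of a non-loop edge $e$ of $G$ is a sum of three \emph{pieces}: the edge $e$ and one path for each end. The lift of a loop is the loop itself, a single piece. If $(g\wedge h)(\tilde e,\tilde f)=1$, then $g\wedge h$ is nonzero on some piece of $\tilde e$ and some piece of $\tilde f$. We fix $\{g,h\}\in S$ and bound the expected weight of the pairs $\{e,f\}$ that arise in each way.

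If the two pieces are the edges $e$ and $f$ themselves, then $\{e,f\}=\{g,h\}$, which has weight at most $\omega(g)\omega(h)$.

Suppose that one piece is the edge $e=g$ and the other is a path containing $h$. Then $\omega(h)=1$, and the ends whose path contains $h$ have expected total weight at most $K$. Together with the symmetric case, this contributes at most $2K\omega(g)\omega(h)$.

Finally, suppose that both pieces are paths. Then $\omega(g)=\omega(h)=1$.
\begin{itemize}
\item If $g$ and $h$ lie in different parts, the contribution is at most $K^2$, by independence.
\item If they lie in one part that satisfies (i), we sum Lemma~\ref{lem:coalesce} over all unordered pairs of ends. The contribution is at most $2\,\E[\varphi_c(g)\varphi_c(h)]\le2K^2$.
\item If they lie in one part $C$ that satisfies (ii), then both $e$ and $f$ have an end in $C$. All such pairs $\{e,f\}$ together have weight at most $\mu(C)^2\le K^2|S_C|$. This covers all pairs of $S_C$ at once.
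\end{itemize}
The claim follows, and we fix an outcome with $\|S'\|\le5K^2\|S\|$.

\paragraph{3) Iteration.}
Each round multiplies the number of non-loop edges by at most $\varepsilon$. After $r\le1+\ln m/\ln L(m)$ rounds, a single vertex remains and the contracted edges form a spanning tree $T$. Let $S^*$ be the final set of pairs. All remaining edges are loops, and $K$ is polylogarithmic in $m$, so
\[
|S^*|=\varepsilon^{-2}\|S^*\|\le L(m)^2(5K^2)^r|S|\le|S|\,L(m)^{O(1)}.
\]

Lifting a chord $e$ through all rounds gives an element of $Z(G)$ that lies in $T+e$ and contains $e$. This element is $z_e$. In each round, a form supported in $S$ pulls back under the lift to a form supported in $S'$. Hence every spoiled pair belongs to $S^*$.\qed

\section{Sorting tournaments}\label{sec:sort}

Ailon, Charikar and Newman~\cite{ACN08} used Quicksort to find a linear order close to a given tournament. In our application the order may be far from the tournament. What we need is that similar tournaments are sorted in similar ways.

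The input is a tournament on a set of \emph{items}, together with a linear \emph{priority order} on the items. Quicksort takes the item of highest priority as the \emph{pivot}. It outputs the recursively sorted predecessors of the pivot, then the pivot, and then its recursively sorted successors. The sets on which it is called are \emph{cells}.

\begin{observation}\label{obs:sort}
Fix the priority order.
\begin{enumerate}
\item[(a)] Reversing the tournament reverses the output.
\item[(b)] Deleting the item of lowest priority does not change the order of the other items.
\item[(c)] Let $M$ be a module, and let $p$ be its item of highest priority. The output is obtained by sorting the tournament with $M\setminus\{p\}$ deleted, and then replacing $p$ by the result of sorting $M$.
\end{enumerate}
\end{observation}

\begin{proof}
Parts (a) and (b) are clear. In (c), the set $M$ stays in one cell until $p$ becomes the pivot. Each of the two new cells consists of a subset of $M$ and a set of other items, and one of these two sets entirely precedes the other. By induction, Quicksort sorts two such sets separately and concatenates the results.
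\end{proof}

Our priorities come from a set of chords, each of which is either \emph{inert} or \emph{active}. There are at most $N$ active chords, and we put $\ell=\log_2(N+2)$. The inert chords come first, in a fixed order, and the active chords follow in a uniformly random order.

The items \emph{carry} pairwise disjoint sets of chords. An item has the priority of its first chord, and the items carrying nothing come last, in a fixed order. The \emph{weight} $w(Y)$ of a set $Y$ of items is the number of chords it carries. A cell is \emph{active} if it has positive weight and all its chords are active. Given the sequence of cells and pivots leading to an active cell $Y$, the chords of $Y$ are in uniformly random order. So an item $p\in Y$ is the pivot with probability $w(p)/w(Y)$.

\begin{lemma}\label{lem:depth}
The expected number of active cells containing a given item is $O(\ell)$. Starting from an active cell $Y$, the expected total weight of the subsequent cells containing a given item is $O(w(Y))$.
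\end{lemma}

\begin{proof}
Consider an active cell of weight $s$. Let $M$ be the set of its items $p$ such that $p$ and its predecessors in the cell have total weight less than $s/8$. Counting weighted pairs inside $M$ gives $w(M)^2/2\le w(M)s/8$, so $w(M)\le s/4$. The same holds for successors. Hence, with probability at least $1/2$, both new cells have weight at most $7s/8$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:stable}
Let the items be chords, each carrying itself. Suppose that two tournaments differ on $d$ pairs, all consisting of active chords. Then the two outputs differ only on pairs of active chords, and the expected number of such pairs is $O(d\ell)$.
\end{lemma}

\begin{proof}
By the triangle inequality we may assume that the tournaments differ on a single pair $\{x,y\}$. The two runs agree unless one of these items, say $x$, is the pivot of a cell $Y$ containing both. Such a cell is active, and given $Y$, one of the two items is its pivot with probability $2/|Y|$. The outputs then differ only within $Y$, where the two runs send $y$ to different sides of $x$.

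Fewer than $|Y|$ pairs in $Y$ contain $y$. On either side of $x$, the run with $y$ and the run without $y$ order the other items in the same way, except within the cell $Y'$ whose pivot is $y$. A cell of size $s$ containing $y$ has pivot $y$ with probability $1/s$. By Lemma~\ref{lem:depth}, the conditional expectation of $|Y'|^2$ is therefore $O(|Y|)$.

So every active cell containing $x$ and $y$ contributes $O(1)$ in expectation. There are $O(\ell)$ such cells in expectation.
\end{proof}

For a tournament $\tau$, put $\Delta(x,p)=1$ if the output and $\tau$ disagree on the pair $\{x,p\}$, and $\Delta(x,p)=0$ otherwise. In particular, $\Delta(p,p)=0$. An item $p\notin\{x,x'\}$ \emph{separates} $x$ and $x'$ if $\tau(x,p)\ne\tau(x',p)$.

\begin{lemma}\label{lem:twins}
Suppose that the items separating $x$ and $x'$ carry $d$ chords in total, all active. Then the items $p$ with $\Delta(x,p)\ne\Delta(x',p)$ carry only active chords, and their expected total weight is $O(d\ell)$.
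\end{lemma}

\begin{proof}
Let $R$ be the union of all cells that contain $x$ or $x'$ and have a separating pivot. Each of these cells is active or has weight zero. An active cell of weight $s$ has a separating pivot with probability at most $d/s$. So $\E\,w(R)=O(d\ell)$ by Lemma~\ref{lem:depth}. It now suffices to show that $\Delta(x,p)=\Delta(x',p)$ for every non-separating item $p\notin R$.

Let $q$ be the pivot of the last cell containing $x$, $x'$ and $p$. Since $p\notin R$, the item $q$ is not separating. If $q\notin\{x,x'\}$, then $x$ and $x'$ go to the same new cell and $p$ does not. Thus both $\tau$ and the output treat $x$ and $x'$ alike with respect to $p$.

Otherwise we may assume that $q=x$. Then $\Delta(x,p)=\Delta(x,x')=0$, which settles the case $p\in\{x,x'\}$. For any other $p$ we may assume, by symmetry, that $x$ precedes $p$. Then $x'$ precedes $p$ as well, and we must show that $x'$ is output before $p$.

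This is clear if $x'$ precedes $x$. If not, $x'$ and $p$ go to the same new cell, all of whose items follow $x$. The pivot $q'$ of the last cell containing $x'$ and $p$ is not separating, so either $q'=x'$ or $x'$ precedes $q'$. In both cases $x'$ is output before $p$.
\end{proof}

\section{Strong Hanani--Tutte with few odd pairs}\label{sec:strong}

The outline of the proof of Theorem~\ref{thm:main} is as follows. We take the tree of Theorem~\ref{thm:tree} and route every chord along it. The chords running along a tree edge form a tournament, which we sort. It then remains to order the ends around each vertex, and this is a separate problem about linear layouts for each vertex. We solve it by a second application of Theorem~\ref{thm:tree}.

In the next two lemmas, $H$ is a loopless multigraph, whose vertices we call \emph{nodes}. Suppose that a linear order $Q_a$ of the edges at each node $a$ is given. A \emph{side function} of an edge $y=ab$ assigns an element of $\Z_2$ to every end of every other edge $f$, subject to three rules:
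\begin{itemize}
\item the end of $f$ at $a$ gets the value $Q_a(f,y)$,
\item the end of $f$ at $b$ gets the value $Q_b(y,f)$, and
\item all ends at any other node get a common value.
\end{itemize}
The function \emph{cuts} $f$ if the two ends of $f$ get different values.

Let $\lambda$ be any layout with the local tournaments $Q_a$. Then $h\mapsto\lambda(h,\hat y)+\lambda(a,b)$ is a side function of $y$, and it cuts $f$ exactly when $I_\lambda(f,y)=1$. For $z\in Z(H)$, the parity of the number of cut edges in $z\setminus\{y\}$ does not depend on the values at the nodes other than $a$ and $b$. Hence \emph{every} side function $s_y$ of $y$ satisfies
\begin{equation}\label{eq:side}
I_\lambda(z,y)=\bigl|\{f\in z\setminus\{y\}: s_y\text{ cuts }f\}\bigr|\pmod 2\qquad\text{for all }z\in Z(H).
\end{equation}

\begin{lemma}\label{lem:convex}
Let $S$ be a set of pairs of edges of $H$ that contains $\supp I_\theta$ for some layout $\theta$. Suppose that every edge $y$ has a side function, with respect to the orders $Q_a$, that cuts only edges $f$ with $\{f,y\}\in S$. Then $H$ has a linear layout $\lambda$ with the local orders $Q_a$ such that $|I_\lambda|\le|S|\,L(|S|)^{O(1)}$ and no pair of $\supp I_\lambda$ contains an $S$-free edge.
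\end{lemma}

Note that $\theta$ need not be related to the orders $Q_a$.

\begin{proof}
We may assume that $H$ is connected, since layouts of the components can be concatenated. By Lemma~\ref{lem:obstruction}(a), $S$ is blocking. For every edge $f$ that is not $S$-free, add an auxiliary loop $f^\circ$ at any node, together with the pairs $\{g,f^\circ\}$ for all $\{g,f\}\in S$. The enlarged set is blocking and has $3|S|$ pairs. Let $T$ be the spanning tree given by Theorem~\ref{thm:tree} for this set. The auxiliary loops serve only for counting.

We order the nodes so that no two edges of $T$ alternate. Root $T$ and consider a node $x$. Let $g_1,\dots,g_r$ be the edges from $x$ to its children, in the order $Q_x$, and suppose that exactly $p$ of them precede the edge to the parent ($p=0$ at the root). If $\sigma_i$ lists the subtree below $g_i$, we list the subtree of $x$ as
\[
\sigma_p,\dots,\sigma_1,\ x,\ \sigma_r,\dots,\sigma_{p+1}.
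\]
By induction, no two edges of this subtree alternate, and the end of the parent edge at $x$ does not lie between the ends of any of them. This defines $\lambda$. Writing $I=I_\lambda$, we have $I(P,P')=0$ for all $P,P'\subseteq T$.

Let $e\notin T$ and $f\in T$. Then $I(e,f)=I(z_e,f)$. If this value is $1$, then by~\eqref{eq:side} there is $g\in z_e$ with $\{g,f\}\in S$. So $f$ is not $S$-free and $\{e,f^\circ\}$ is spoiled.

Now let $e,f\notin T$ be such that $\{e,f\}$ is not spoiled. We show that $I(e,f)=0$. From $I(z_e+e,\,z_f+f)=0$ we get
\[
I(e,f)=I(z_e,z_f)+I(z_e,f)+I(z_f,e).
\]
The last two terms vanish by~\eqref{eq:side}, because $f\notin z_e$ and $e\notin z_f$. If $z_e$ and $z_f$ have no common edge, then $S$ does not join them, and summing~\eqref{eq:side} over $y\in z_f$ gives $I(z_e,z_f)=0$.

Otherwise, $z_e\cup z_f$ consists of three internally disjoint paths with common endpoints, namely $z_e\cap z_f$, $z_e\setminus z_f$ and $z_f\setminus z_e$. No two of them are joined by $S$. By Lemma~\ref{lem:obstruction}(b), one of them is a single edge $y$. Let $P$ and $P'$ be the other two. An alternating form has the same value on all bases of a two-dimensional space over $\Z_2$, so
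\[
I(z_e,z_f)=I(y+P,\,y+P').
\]
An edge of $y+P$ and a different edge of $y+P'$ always lie on different paths, and hence do not form a pair of $S$. So the right-hand side is zero by~\eqref{eq:side}.

Thus $|I_\lambda|$ is at most the number of spoiled pairs. An $S$-free edge $e\notin T$ is in no spoiled pair, since all edges of $z_e$ are $S$-free. An $S$-free edge $f\in T$ was excluded above.
\end{proof}

\begin{lemma}\label{lem:round}
Let the edges of $H$ be chords with random priorities as in Section~\ref{sec:sort}. Let $\theta$ be a layout of $H$ such that $\supp I_\theta$ consists of pairs of active chords, and let $Q_a$ be the result of sorting $\theta_a$. Then for every outcome there is a linear layout $\lambda$ with the local orders $Q_a$ such that $\supp I_\lambda$ consists of pairs of active chords, and
\[
\E|I_\lambda|\le|I_\theta|\,L(N)^{O(1)}.
\]
\end{lemma}

\begin{proof}
For distinct nodes put $o(a,b,c)=\theta(a,b)+\theta(b,c)+\theta(c,a)$. This value is invariant under cyclic shifts, and it changes under transpositions. For distinct nodes $a,b,c,x,x'$, the definition of $I_\theta$ gives
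\begin{align}
I_\theta(e,f)&=\theta_a(e,f)+o(a,b,c)&&\text{if } e=ab,\ f=ac,\label{eq:adj}\\
I_\theta(e,f)&=\theta_a(e,f)+\theta_b(f,e)&&\text{if $e\ne f$ both join $a$ and $b$},\label{eq:par}\\
I_\theta(y,f)&=o(a,x,b)+o(a,x',b)&&\text{if } y=ab,\ f=xx'.\label{eq:ind}
\end{align}

\paragraph{1) Making parallel edges into modules.}
We define new local tournaments $\tau_a$. For $e=ab$ and $f=ac$ with $b\ne c$, put $\tau_a(e,f)=o(a,b,c)$. On each class of parallel edges, keep $\theta$ at one of the two nodes and use its reverse at the other. By~\eqref{eq:adj} and~\eqref{eq:par}, the tournaments $\tau_a$ differ from the $\theta_a$ only on pairs of $\supp I_\theta$, and on each such pair at only one node. Let $Q'_a$ be the result of sorting $\tau_a$. By Lemma~\ref{lem:stable}, the orders $Q'_a$ and $Q_a$ differ only on pairs of active chords, and on $O(|I_\theta|\ell)$ pairs in total in expectation.

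For each node $a$, consider also the tournament $o(a,\cdot,\cdot)$ on all the other nodes, where a node $x$ carries the edges between $a$ and $x$. Let $R_a$ be the result of sorting it, and let $\Delta_a$ be the function $\Delta$ of Lemma~\ref{lem:twins} for this tournament. Each class of parallel edges at $a$ is a module of $\tau_a$. By Observation~\ref{obs:sort},
\begin{align*}
Q'_a(e,f)&=R_a(b,c)=o(a,b,c)+\Delta_a(b,c)&&\text{if } e=ab,\ f=ac,\ b\neq c,\\
Q'_a(e,f)&=Q'_b(f,e)&&\text{if $e$ and $f$ both join $a$ and $b$}.
\end{align*}

\paragraph{2) Side functions.}
For an edge $y=ab$, let $s_y$ be the side function with respect to the orders $Q'_a$ whose value at a node $x\notin\{a,b\}$ is
\[
o(a,x,b)+\Delta_a(x,b)+\Delta_b(x,a).
\]
The two formulas above show the following.
\begin{itemize}
\item No edge parallel to $y$ is cut.
\item An edge $ac$ with $c\ne b$ is cut if and only if $\Delta_b(c,a)\neq0=\Delta_b(a,a)$.
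\item An edge $bc$ with $c\ne a$ is cut if and only if $\Delta_a(c,b)\neq0=\Delta_a(b,b)$.
\end{itemize}
For independent edges we use~\eqref{eq:ind}. In all cases we find that if $s_y$ cuts $f=xx'$, then either $I_\theta(y,f)=1$, or the endpoints of $y$ can be named $a$ and $b$ so that
\begin{equation}\label{eq:bad}
a\notin\{x,x'\}\qquad\text{and}\qquad\Delta_a(x,b)\ne\Delta_a(x',b).
\end{equation}

Fix $f=xx'$ and a node $a\notin\{x,x'\}$. If a node $p$ separates $x$ and $x'$ in the tournament $o(a,\cdot,\cdot)$, then by~\eqref{eq:ind} every edge $y=ap$ satisfies $I_\theta(y,f)=1$. So the separating nodes carry only active chords. Let $d(a,f)$ be the number of these chords. By Lemma~\ref{lem:twins}, the edges $y=ab$ satisfying~\eqref{eq:bad} are all active, and their expected number is $O(d(a,f)\ell)$. If $f$ is inert, then $d(a,f)=0$ and there are no such edges. Moreover, $\sum_{a,f}d(a,f)\le4|I_\theta|$.

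\paragraph{3) Ordering the nodes.}
Let $S$ consist of $\supp I_\theta$ and all pairs $\{f,y\}$ such that $s_y$ cuts $f$. We have shown that $S$ consists of pairs of active chords and that $\E|S|=O(|I_\theta|\ell)$. In particular, $|S|\le N^2$. Lemma~\ref{lem:convex} yields a linear layout with the local orders $Q'_a$ and with at most $|S|\,L(N)^{O(1)}$ alternating pairs, all consisting of active chords. Finally we replace each $Q'_a$ by $Q_a$. This affects only the pairs on which these orders differ, and those were counted in step~1.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The components of $G$ can be drawn separately, so we assume that $G$ is connected.

\paragraph{1) Choosing the tree.}
Let $A$ be the form supported on the $k$ independent odd pairs of $\mathcal D$, and let $\theta$ be the layout from Lemma~\ref{lem:drawing}. By Lemma~\ref{lem:obstruction}(a), the set $\supp A$ is blocking. Let $T$ be the tree given by Theorem~\ref{thm:tree} for this set, and let $B$ be the set of pairs of chords $\{e,f\}$ with $A(z_e,z_f)=1$. All these pairs are spoiled, so $|B|\le k\,L(k)^{O(1)}$.

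We declare a chord active if it belongs to a pair of $B$, and inert otherwise, and we put $N=2|B|$. If a chord $e$ is independently even in $\mathcal D$, then so are all edges of $z_e$, and hence $e$ is inert.

\paragraph{2) Distributing the odd pairs among the vertices.}
For every vertex $v$ of $G$ we define a loopless multigraph $H_v$. Its nodes are the ends at $v$. Every chord $e$ whose cycle $z_e$ passes through $v$ is an edge of $H_v$, joining the two ends at $v$ used by $z_e$. Thus, if $h$ is an end of a tree edge $g$, the edges at the node $h$ are the chords whose cycles contain $g$. If $h$ is an end of a chord, there is only one edge at $h$.

We give $H_v$ a layout $\eta^v$ whose tournament on the nodes is $\theta_v$. For the moment, the local tournaments are arbitrary, except that those at the two ends of each tree edge are reverse to each other. For distinct edges $e,f$ of $H_v$ we have
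\[
I_{\eta^v}(e,f)=\theta_v\bigl((\hat z_e)_v,(\hat z_f)_v\bigr)+\sum_{h\in(\hat z_e)_v\cap(\hat z_f)_v}\eta^v_h(e,f).
\]
We add these equations over all vertices $v$ common to $z_e$ and $z_f$. Each common edge of the two cycles contributes exactly $1$ through its two ends. By~\eqref{eq:cycles},
\[
\sum_v I_{\eta^v}(e,f)=I_\theta(z_e,z_f)=A(z_e,z_f).
\]

The cycles $z_e$ and $z_f$ are disjoint or meet in a path of $T$. Reversing the pair $\{e,f\}$ at both ends of an edge $uv$ of this path changes $I_{\eta^u}(e,f)$ and $I_{\eta^v}(e,f)$, and nothing else. Going along the path, we can make $I_{\eta^v}(e,f)$ vanish at all its vertices except possibly the last one. After doing this for every pair of chords, we have
\[
\supp I_{\eta^v}\subseteq B\quad\text{for all } v,\qquad\qquad\sum_v|I_{\eta^v}|=|B|.
\]

\paragraph{3) Sorting.}
Choose a single random priority order of the chords, and apply Lemma~\ref{lem:round} to all the multigraphs $H_v$. For some outcome we obtain linear layouts $\lambda^v$ with
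\[
\sum_v|I_{\lambda^v}|\le|B|\,L(N)^{O(1)}\le k\,L(k)^{O(1)},
\]
in which no inert chord alternates with another chord. By Observation~\ref{obs:sort}(a), the local orders at the two ends of each tree edge are still reverse to each other.

\paragraph{4) Drawing the graph.}
Embed $T$ in the plane, together with a short stub for each end of a chord, so that the clockwise order of the ends at each vertex $v$ is the order of the nodes in $\lambda^v$. Let $\Omega$ be a closed topological disc around $T$, composed of small discs around the vertices and thin bands along the edges, such that the stubs end on its boundary.

For each chord $e$, connect the tips of its two stubs by an auxiliary curve in $\Omega$ that follows $T$. In the disc of $v$ we use straight segments, whose endpoints lie on the boundary circle in the clockwise order $\lambda^v$. In each band the curves run side by side without crossings. This is possible because the orders at the two ends of the band are reverse to each other.

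The curves of $e$ and $f$ cross only if $I_{\lambda^v}(e,f)=1$ for some $v$. They must cross if the stubs of $e$ and $f$ alternate along the boundary of $\Omega$. So the stubs alternate for at most $k\,L(k)^{O(1)}$ pairs of chords, and none of these pairs contains an inert chord.

Now erase the auxiliary curves. On the sphere, the outside of $\Omega$ is again a disc. We complete the chords in this disc so that two chords cross once if their stubs alternate, and do not cross otherwise. The resulting drawing of $G$ has at most $k\,L(k)^{O(1)}$ crossings. The edges of $T$ and the inert chords are free of crossings, and they include all independently even edges of $\mathcal D$.\qed

\section{Counterexample on three connected clusters}\label{sec:clusters}

In this section we prove Theorem~\ref{thm:clustered}. By~\cite[Theorem~4]{FKMP15}, there is a flat clustered cycle $C$ with three clusters that is not c-planar but has a clustered drawing without odd pairs. We fix this cycle and this drawing.

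Replace every edge $uv$ of $C$ by $W$ paths $uxv$, where each new vertex $x$ belongs to the cluster of $u$. Draw these paths side by side along $uv$, with their middle vertices close to $u$. The drawing is still clustered and has no odd pairs. Next, connect the original vertices of each cluster by a path drawn inside the disc of that cluster. The clustered graph is now c-connected. We have added $O(1)$ edges to a graph with $O(W)$ edges, so there are $O(W)$ odd pairs.

Consider any clustered drawing of this graph. For every edge of $C$, choose one of its $W$ paths uniformly and independently at random. Each chosen path meets the boundary of each cluster at most once, and it contains a simple arc with the same endpoints. These arcs form a clustered drawing of $C$. Since $C$ is not c-planar, two of the chosen paths cross. A fixed crossing between paths that replace different edges of $C$ is chosen with probability $1/W^2$. Hence the drawing has at least $W^2$ crossings.\qed

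\section{Concluding remarks}\label{sec:remarks}

We do not claim that the factor $L(k)^C$ in Theorem~\ref{thm:main} is optimal. Apart from the two applications of Theorem~\ref{thm:tree}, the proof loses only one logarithmic factor. A polylogarithmic version of Theorem~\ref{thm:tree} would therefore give $\crn(G)\le\iocr(G)\log^{O(1)}(\iocr(G)+2)$. We do not know whether $\ocr(G)=O(\iocr(G))$.

Theorem~\ref{thm:clustered} needs three clusters. For two clusters the strong Hanani--Tutte theorem holds with no connectivity assumption~\cite[Theorem~2]{FKMP15}, and we expect it to be stable.

\begin{conjecture}
If a flat clustered graph with two clusters has a clustered drawing with $k$ independent odd pairs, then it has a clustered drawing with $k^{1+o(1)}$ crossings.
\end{conjecture}

\end{document}
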